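# The log-concave maximum likelihood estimator in linear regression is instance-optimal and efficient

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study linear regression in which the coefficients and a log-concave error density are fitted jointly by maximum likelihood. For every log-concave error law, we prove that this estimator attains the minimax error of an oracle that knows the law, up to a constant. The bound is non-asymptotic, holds at all confidence levels, covers sparse regression, and needs neither symmetry nor finite Fisher information. When the Fisher information is finite, the estimator is efficient and satisfies Wilks' theorem. Without sparsity constraints, the same guarantees are achieved by $O(\log n)$ convex programs.

## 1. Problem and results

We observe $n$ independent copies of $(X,Y)$, where
$$Y=X^\top\theta_0+\varepsilon$$
and $\varepsilon$ is independent of $X$ with an unknown log-concave density $f_0$. We treat two models.

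* **(G)** The density $f_0$ is arbitrary, so it absorbs the intercept. Put $X^c=X-\mathbb EX$.
* **(S)** The density $f_0$ is even. Put $X^c=X$. The case $X\equiv1$ is the symmetric location problem.

Assume that $\Sigma=\mathbb E X^c(X^c)^\top$ is invertible and that $\xi=\Sigma^{-1/2}X^c$ satisfies $\mathbb E e^{|v^\top\xi|/K}\le2$ for all unit vectors $v$. Constants $c,C$, and those implicit in $\asymp$, depend only on $K$ unless stated otherwise.

The parameter lies in the set $\Theta\subset\mathbb R^p$ of $s$-sparse vectors, where $1\le s\le p$. Put $d=s\log(ep/s)$. Ordinary regression is the case $s=p=d$.

The profile log-likelihood is
$$L(\theta)=\max_f\frac1n\sum_{i=1}^n\log f(Y_i-X_i^\top\theta),$$
where $f$ ranges over log-concave densities, required to be even in (S). The MLE $\hat\theta$ is any maximizer of $L$ over $\Theta$. The benchmark for its error is the Hellinger modulus
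$$\omega_H(\eta)=\sup\{t\ge0:H^2(f_0,f_0(\cdot-t))\le\eta\},\qquad H^2(f,g)=1-\int\sqrt{fg}.$$
It has order $\sqrt\eta$ for Gaussian errors, $\sqrt{\eta/\log(1/\eta)}$ for triangular errors, and $\eta$ for uniform or exponential errors.

### Previous results

**The MLE.** Dümbgen, Samworth and Schuhmacher [6] introduced the regression MLE and proved its consistency. For symmetric location with finite Fisher information, Laha [11] obtained the rate $O_P(n^{-2/5})$. To my knowledge, even $\sqrt n$-consistency has remained open. Laha also proved efficiency of truncated one-step estimators under a Lipschitz condition on the score, and conjectured that truncation is unnecessary. Efficient estimators that use tuning parameters go back to Stone [13] and Bickel [1]; see also [7].

**Adaptive rates, by any estimator.** Let $\beta$ be the failure probability. Following Kao, Xu and Zhang [9], Compton and Valiant [4] attained the oracle rate for symmetric location up to logarithms. Wang and Gao [14] removed the logarithms in that one-dimensional problem, with an estimator that depends on $\beta$.

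For regression with symmetric log-concave errors and sub-Gaussian design, Compton and Schramm [3] obtained the error bound
$$C\,\omega_H\big(Cd\log^4(64n/\beta)/n\big)$$
in polynomial time. Their computationally intractable estimator has three logarithms instead of four. For Gaussian design and symmetric unimodal errors they proved the lower bound $c\,\omega_H(cd/n)$. The papers [3, 4, 14] also cover some symmetric laws that are not log-concave, which we do not treat.

### New results

Section 2 defines a second estimator $\check\theta$ for the case $s=p$. It uses $O(\log n)$ linear programs and univariate log-concave fits. Neither $\hat\theta$ nor $\check\theta$ uses $K$, $\Sigma$ or a confidence level.

**Theorem 1.** Let $x\ge1$ and $\delta=(d+x)/n\le c$. In either model, with probability at least $1-e^{-x}$, an MLE exists and every MLE satisfies
$$|\Sigma^{1/2}(\hat\theta-\theta_0)|\le C\omega_H(\delta),\qquad L(\hat\theta)-L(\theta_0)\le C\delta .$$
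If $s=p$, the same bounds hold for $\check\theta$.

**Theorem 2.** Suppose that $X=\xi$, $x\ge2$ and $\delta=(d+x)/n\le c$. Every estimator $\theta^*$, even one that knows $f_0$, satisfies
$$\sup_{\theta_0\in\Theta}\mathbb P\big(|\theta^*-\theta_0|\ge c\,\omega_H(\delta)\big)\ge e^{-x}.$$

**Theorem 3.** Let $s=p=d=o(n)$, with $K$ and $f_0$ fixed. Suppose that $f_0$ is absolutely continuous and $I=\int f_0'^2/f_0<\infty$. Put $S_n=-n^{-1}\sum_i(f_0'/f_0)(\varepsilon_i)\xi_i$. Then
$$|\Sigma^{1/2}(\hat\theta-\theta_0)-S_n/I|=o_P(\sqrt{d/n}),\qquad 2n\{L(\hat\theta)-L(\theta_0)\}=n|S_n|^2/I+o_P(d),$$
and the same holds for $\check\theta$. In particular, for a fixed design law,
$$\sqrt n(\hat\theta-\theta_0)\Rightarrow N(0,(I\Sigma)^{-1}),\qquad 2n\{L(\hat\theta)-L(\theta_0)\}\Rightarrow\chi^2_d .$$

This covariance is the information bound when $f_0$ is known (up to translation in (G)). The next result proves Laha's conjecture for her "partial MLE" density estimator.

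**Corollary 4.** In the symmetric location problem with $I<\infty$, let $\theta^\circ$ be $\sqrt n$-consistent, and let $e^\psi$ be the even log-concave MLE of the residuals $Y_i-\theta^\circ$. Then
$$\theta^\circ-\frac{\sum_i\psi'(Y_i-\theta^\circ)}{\sum_i\psi'(Y_i-\theta^\circ)^2}=\theta_0+S_n/I+o_P(n^{-1/2}).$$
Here $\psi'$ is any finite one-sided derivative. It may also be set to zero at the two ends of the support.

### The idea

We start from the *misspecified local asymptotic normality* of Chae, Lin and Dunson [2]. Under symmetric errors, the score of every symmetric working density is centred, even when that density is wrong. One can therefore expand the likelihood uniformly over working densities.

Their expansion uses the smoothness of Gaussian mixtures, whereas a fitted log-concave density has kinks and jumps to zero at the extreme residuals. We rewrite the likelihood exactly as a maximum of rank criteria. The linear term of every such criterion is centred, by symmetry in (S) and by centring the design in (G). We bound these criteria uniformly and then locate the fitted one by induction over quantile scales.

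### Standard tools

For independent centred $V_i$ with $\mathbb Ee^{|V_i|/K}\le2$, Bernstein's inequality gives
$$\mathbb P\Big(\big|\textstyle\sum a_iV_i\big|>t\Big)\le2\exp\{-c\min(t^2/|a|^2,\ t/|a|_\infty)\}.$$
For a class of sets of VC dimension at most $V\le n$, the relative VC inequality gives, with probability at least $1-e^{-y}$ and uniformly over the class,
$$|P_nE-PE|\le C(\sqrt{\gamma PE}+\gamma),\qquad\gamma=\{V\log(en/V)+y\}/n .$$

We use the following facts from [5, 6]. Let $r\in\mathbb R^N$ be a non-constant sample with distribution function $F_N$.

* **(F1)** Its log-concave MLE $\hat f$ is unique and has support $[\min r,\max r]$. There, $\log\hat f$ is continuous and piecewise affine. The breakpoints and the two endpoints are called *knots*.
* **(F2)** We have $\int_{-\infty}^y(F_N-\hat F)\ge0$, with equality at knots. Also $\int\log\hat f\,dF_N=\int\hat f\log\hat f$.
* **(F3)** The maximal likelihood and the fitted density are continuous under Wasserstein-1 convergence to a non-degenerate law. The densities converge in $L^1$, and locally uniformly inside the limiting support.

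Write $Q_N$ and $\hat Q$ for the quantile functions. By (F2), $F_N(y-)\le\hat F(y)\le F_N(y)$ at knots. The convex ordering in (F2) is equivalent to
$$\int_0^u\hat Q\ge\int_0^uQ_N,\qquad\text{with equality at }u=1.\tag{1}$$

## 2. The likelihood in quantile coordinates

### 2.1 A common form for both models

In (G), let $N=n$ and take the pairs $(\varepsilon_i,\xi_i)$. In (S), let $N=2n$ and take the pairs $\pm(\varepsilon_i,\xi_i)$. Sort them as $(e_i,Z_i)$ with $e_1<\dots<e_N$.

The array $Z$ is independent of $e$. Its rows are centred and isotropic and satisfy the same tail bound as $\xi$. The rows $Z_1,\dots,Z_n$ are i.i.d., and in (S) we have $Z_{N+1-i}=-Z_i$. Thus Bernstein's inequality applies to $\sum a_iv^\top Z_i$ in both models.

Put $h=\Sigma^{1/2}(\theta_0-\theta)$. Then $L(\theta)$ is the maximal average log-likelihood of $r=e+Zh$ over all log-concave densities. In (G) this follows from translation invariance, and in (S) from uniqueness of the MLE. When $n\ge s+2$, almost surely $r$ is non-constant for all $\theta\in\Theta$.

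The vector $h$ lies in $\mathcal C=\Sigma^{1/2}(\Theta-\Theta)$, a union of at most $e^{2d}$ subspaces of dimension at most $2d$. Taking $\frac12$-nets, we obtain a set $\mathcal V$ of at most $e^{Cd}$ unit vectors such that $\operatorname{conv}(2\mathcal V)$ contains the unit ball of $\mathcal C$.

For fixed $g_i\ge0$ and $t>0$, with probability at least $1-2e^{Cd-y}$,
$$\sup_{h\in\mathcal C,\ |h|\le t}\ \sum_i(|Z_i^\top h|-g_i)_+\le4Kt\Big(\sum_ie^{-g_i/(2Kt)}+y\Big).\tag{2}$$
Indeed, convexity reduces the supremum to $2t\mathcal V$. Then use $\mathbb E\exp\{(|v^\top Z_i|/K-a)_+\}\le1+2e^{-a}$ and Markov's inequality, separately on the two halves of the array in (S).

Let $F_0$ and $Q_0$ be the distribution and quantile functions of $f_0$. Put $U_i=F_0(e_i)$, $U_0=0$ and $U_{N+1}=1$. For $i<j$ and $0<a\le\frac12$,
$$\mathbb P\Big(\Big|\frac{N(U_j-U_i)}{j-i}-1\Big|>a\Big)\le Ce^{-ca^2(j-i)}.\tag{3}$$
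This is Bernstein's inequality applied to the representation of uniform spacings by normalized exponentials. In (S), the variables $2U_1,\dots,2U_n$ are uniform order statistics and $U_{N+1-i}=1-U_i$.

### 2.2 Profiles

A *profile* is a positive concave function on $(0,1)$. A log-concave density $f$ with quantile function $Q$ has the profile $f\circ Q$, whose derivative is $(\log f)'\circ Q$. This classical representation is also used in [7]. Write $J_0=f_0\circ Q_0$ and $\bar u=\min(u,1-u)$. Every profile satisfies
$$J(v)\ge J(u)\min\Big(\frac vu,\frac{1-v}{1-u}\Big),\qquad|J'(u)|\le J(u)/\bar u.\tag{4}$$

For $0<\eta\le\frac12$, let $J^\eta$ equal $J$ on $[\eta,1-\eta]$ and go linearly to zero on the two remaining intervals. It is a profile and $J^\eta\le J$. By (4), $J/J^\eta\le2\eta/\bar u$ when $\bar u\le\eta$. Hence
$$\int_0^1\log(J/J^\eta)\le4\eta.\tag{5}$$

For functions vanishing at $0$ and $1$, write $\langle G,J\rangle=\int G'J'$ and $\|J\|^2=\langle J,J\rangle$. If $J$ is also concave and Lipschitz, then $\mu_J=-J''$ is a finite positive measure and $\langle G,J\rangle=\int G\,d\mu_J$. On such profiles the inner product is therefore increasing in each argument. Define
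$$I_\eta=\|J_0^\eta\|^2,\qquad\omega(\eta)=\sqrt{\eta/I_\eta}.$$
We prove Theorems 1 and 2 with $\omega$ in place of $\omega_H$, and show in Section 6 that $\omega\asymp\omega_H$. For even densities, an equivalent quantile formula for $\omega_H$ appears in [14].

Cauchy–Schwarz gives the first inequality below. The others follow from $J_0^\eta\le J_0^\rho\le(2\eta/\rho)J_0^\eta$ for $\rho\le\eta$:
$$\omega(\eta)J_0^\eta(u)\le\bar u,\qquad\omega(\rho)\le\omega(\eta)\le2(\eta/\rho)^{3/2}\omega(\rho).\tag{6}$$

### 2.3 A variational formula

Define
$$D_J(r)=\int_{(0,1)}J\,dQ_N=\sum_{k=1}^{N-1}J(k/N)(r_{(k+1)}-r_{(k)}).$$
If $J$ vanishes at both ends, then
$$D_J(r)=-\frac1N\sum_ia_i(J)\,r_{(i)},\qquad a_i(J)=N\int_{(i-1)/N}^{i/N}J'.$$
This is Jaeckel's rank dispersion [8], a convex piecewise linear function of $r$. Finally, let
$$\mathrm{IS}(J,G)=\int_0^1\Big(\frac JG-1-\log\frac JG\Big)\ge0$$
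be the Itakura–Saito divergence.

**Lemma 5.** Let $\hat J$ be the profile of the log-concave MLE of $r$, and let $L$ be its average log-likelihood. For every profile $J$,
$$1+\int\log J-D_J(r)\le L-\mathrm{IS}(J,\hat J),$$
with equality at $J=\hat J$.

*Proof.* We have $d\hat Q=du/\hat J$, and $\hat Q-Q_N$ vanishes at both ends. Integration by parts gives
$$D_J(r)-\int J/\hat J=\int J'(\hat Q-Q_N).$$
The right side is nonnegative by (1), because $J'$ is nonincreasing. By (F2), $L=\int\log\hat J$. This proves the inequality.

Put $\hat\psi=\log\hat f$. Concavity and (F2) give
$$0=\int\{\hat\psi(Q_N)-\hat\psi(\hat Q)\}\le\int\hat J'(Q_N-\hat Q).$$
So the right side of the first display is zero when $J=\hat J$. ∎

Let $J_\theta$ be the fitted profile at $\theta$, and put $\tilde J=J_{\theta_0}$. The profile $\tilde J$ depends only on $e$. Set
$$\Delta_J(h)=D_J(e+Zh)-D_J(e).$$
Apply Lemma 5 at $\theta$ and at $\theta_0$, and use (5) and $D_{J^\rho}\le D_J$. For every $\rho\le\frac12$ we obtain
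$$-\Delta_{\tilde J^\rho}(h)-4\rho\ \le\ L(\theta)-L(\theta_0)\ \le\ -\Delta_{J_\theta^\rho}(h)-\mathrm{IS}(J_\theta^\rho,\tilde J)+4\rho.\tag{7}$$
This is a version of the profile likelihood sandwich of Murphy and van der Vaart [12].

**Definition of $\check\theta$.** Start from $\theta^{(0)}=0$. For $l=1,\dots,\lceil\log_2N\rceil$, put $\rho=2^{-l}$ and $J=J_{\theta^{(l-1)}}$. Let $\theta^{(l)}$ minimize $D_{J^\rho}$ of the residual vector, which is symmetrized in (S). This is a linear program. Return the iterate with the largest value of $L$.

## 3. The fit at the true parameter

**Lemma 6.** There are universal constants such that, with probability at least $1-Ce^{-cN\eta}$,
$$cJ_0(u)\le\tilde J(u)\le CJ_0(u)\qquad\text{for all }u\in[\eta,1-\eta].$$

*Proof.* We may assume that $N\eta$ is large. Let $\tilde f,\tilde F,\tilde Q$ describe the fit to $e$, and put $T=F_0\circ\tilde Q$.

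Apply (3) with $i=0$ and $a=\frac12(N\eta/j)^{1/4}$, and sum over $j\ge N\eta$. With the stated probability, for all $b\ge\eta$,
$$|F_0(y)-F_N(y)|+1/N\le C\eta^{1/4}b^{3/4}\qquad\text{whenever }F_N(y)\le b+1/N.\tag{8}$$
For $k\le N/2$, the sum $\sum_{i<k}\log(U_k/U_i)$ has the Gamma$(k-1)$ law. So we may also assume that
$$k^{-1}\sum_{i\le k}\log U_i\ge\log(k/N)-C\qquad(N\eta/2\le k\le N/2).$$
We assume the reflected statements too, and show that
$$cu\le T(u)\le Mu\qquad(\eta\le u\le\tfrac12)\tag{9}$$
for a universal $M$.

*Lower bound.* For $k=\lfloor Nu\rfloor$, (1) gives $\tilde Q(u)\ge k^{-1}\sum_{i\le k}e_i$. Since $\log F_0$ is increasing and concave, $\log T(u)\ge k^{-1}\sum_{i\le k}\log U_i$. Thus $T(u)\ge cu$. By reflection, $1-T(\frac12)\ge c$.

*Upper bound.* Suppose that $T(u)>Mu$, with $M$ large. Choose $a\le u\le b$ such that $\tilde Q(a)$ and $\tilde Q(b)$ are consecutive knots. By (8), $T(a)\le Cu$ and $T(b)\le Cb$, so $b/u\ge M/C$. With $\zeta=C(u/b)^{1/4}$, (8) also gives
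$$|T(b)-b|\le\zeta b,\qquad|F_0-F_N|\le\zeta b\ \text{ on }(-\infty,\tilde Q(b)].$$
Since $T(u)-T(a)\ge Mu/2$ and $\int_0^u\sqrt{u/v}\,dv=2u$, some $w\in(a,u)$ satisfies
$$T'(w)\ge(M/4)\sqrt{u/w}.\tag{10}$$

Suppose first that $\tilde f$ is nonincreasing between the two knots. The hazard rate of $f_0$ is nondecreasing, so $T'/(1-T)$ is nondecreasing on $(a,b)$. For $v=\min(b,\frac12)\ge2u$, it follows that $-\log(1-T(v))\ge Mv/8$. But this quantity is at most $Cv$, because $T(b)\le(1+\zeta)b$ and $1-T(\frac12)\ge c$. This is a contradiction.

Suppose instead that $\tilde f$ is increasing there. By (4), $\tilde J$ varies by a factor of at most $4$ on $[b/4,b]$. On $(a,b)$, the function
$$g(v)=\log T'(v)=(\log f_0-\log\tilde f)(\tilde Q(v))$$
is a concave function of $\tilde Q(v)$, and $g(w)>0$. Hence on $[w,b]$ the function $R(v)=T(v)-v$ is nondecreasing up to some point, and concave and nonincreasing after it.

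Let $v\in\{b/4,b/2\}$ and suppose that $R(v)>0$. Then $\min(R,R(v))$ is concave on $[v,b]$, so
$$R(z)\ge R(v)\frac{b-z}{b-v}-\zeta b\qquad(v\le z\le b).$$
By (F2), $\int_{\tilde Q(v)}^{\tilde Q(b)}(F_N-\tilde F)\le0$, and therefore $\int_v^b(R-\zeta b)/\tilde J\le0$. Together these give $R(v)\le16\zeta b$.

We also know that $R(u)>0$, $u\le b/8$ and $R(b)\ge-\zeta b$. The mean value theorem yields $v_1\in(u,b/4)$ and $v_2\in(b/2,b)$ with $g(v_1)\le C\zeta$ and $g(v_2)\ge-C\zeta$. Since $v/\tilde J(v)$ is nondecreasing, $\tilde Q$ is convex in $\log v$. Concave extrapolation now gives
$$g(w)\le C\zeta\Big(1+\frac{\tilde Q(v_1)-\tilde Q(w)}{\tilde Q(v_2)-\tilde Q(v_1)}\Big)\le C\zeta\{1+\log(b/u)+\log(u/w)\}.$$
For large $M$ this contradicts (10). So (9) holds.

*Conclusion.* Put $\Lambda=2M/c$ and $u_0=1/(2M\Lambda)$. Replacing $\eta$ by $u_0\eta$, we may assume that $\eta\le u_0$. For $\eta\le u\le u_0$,
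$$\int_u^{\Lambda u}\frac{dv}{\tilde J(v)}=\int_{T(u)}^{T(\Lambda u)}\frac{dv}{J_0(v)}.$$
By (4) and (9), the two sides have orders $u/\tilde J(u)$ and $u/J_0(u)$. Inequality (4) extends the comparison to $[u_0,\frac12]$, and reflection covers the other half. ∎

## 4. Uniform bounds over working profiles

Call $\eta$ *dyadic* if it belongs to $\{\frac12,\frac14,\dots\}$. With $A$ a universal constant fixed in Section 5, define
$$\mathcal N_\eta=\big\{J^\eta:\ |\log(J/\tilde J)(u)|\le A(\eta/\bar u)^{1/3}\text{ whenever }\bar u\ge\eta\big\}.$$

**Proposition 7.** Let $0<\kappa\le\frac18$, and let $\eta$ be dyadic with $N\eta\ge C_\kappa d$. With probability at least $1-e^{-c_\kappa N\eta}$, the following holds for all $J\in\mathcal N_\eta$ and $h\in\mathcal C$, where $\sigma=|h|/\omega(\eta)$:
$$\Delta_J(h)\ge\eta\sigma\{c\min(\sigma,1)-C\kappa\},\qquad\Delta_J(h)\le C\eta\sigma\ \text{ if }\sigma\le c_*.\tag{11}$$
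The constants $c,C,c_*$ do not depend on $\kappa$.

*Proof.* Work on the event of Lemma 6, so that $J\asymp J_0^\eta$ for all $J\in\mathcal N_\eta$. Write $\omega=\omega(\eta)$.

Let $D_u(r)=u\int_0^1Q_N-\int_0^uQ_N$. The representation $J(v)=\int(\min(u,v)-uv)\,\mu_J(du)$ gives $D_J=\int D_u\,\mu_J(du)$. Decompose
$$D_u(e+Zh)-D_u(e)=h^\top W(u)+B_u(h).$$
Both terms are linear in $u$ between multiples of $1/N$. At $u=k/N$, with $r=e+Zh$, they are given by
$$W(u)=\frac1N\sum_i(u-1_{i\le k})Z_i,\qquad NB_u(h)=\sum_{i\le k}r_i-\min_{|S|=k}\sum_{i\in S}r_i\ge0.$$
Thus $\Delta_J(h)=h^\top\langle W,J\rangle+\int B_u(h)\,\mu_J(du)$.

Put
$$\Gamma_\eta=\sum_{j\ge0:\ 2^j\eta\le1/2}2^{-13j/24}\{J_0(2^j\eta)+J_0(1-2^j\eta)\}.$$
Cauchy–Schwarz, (4) and Hardy's inequality $\int(J_0^\eta/\bar u)^2\le4I_\eta$ give
$$\Gamma_\eta\le C\sqrt{\eta I_\eta}=C\eta/\omega.$$
The measure $\mu_J$ is supported on $[\eta,1-\eta]$. By (4), it gives mass at most $CJ_0(u)/u$ to $[u,\min(2u,\frac12)]$, and similarly on the right half. Hence
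$$\int\eta^{3/4}\bar u^{1/4}\,d\mu_J\le C\Gamma_\eta,\qquad\int J_0\,d\mu_J=\langle J_0^\eta,J\rangle\asymp I_\eta.\tag{12}$$

**Step 1: the linear term.** We have $\langle W,\tilde J^\eta\rangle=-N^{-1}\sum a_iZ_i$, where the coefficients $a_i=a_i(\tilde J^\eta)$ depend only on $e$. They satisfy $N^{-1}\sum a_i^2\le CI_\eta$ and $|a_i|\le C/\omega$. By Bernstein's inequality and a union bound over $\mathcal V$, with the required probability,
$$|h^\top\langle W,\tilde J^\eta\rangle|\le C\kappa\eta\sigma\qquad(h\in\mathcal C).$$

Cut each block $[2^j\eta,2^{j+1}\eta]\subset[\eta,\frac12]$, and its reflection, into $\lceil2^{j/6}\rceil$ equal *cells of level $j$*. Regard the two end intervals as cells of level $0$. A cell of level $j$ has length of order $\eta2^{5j/6}$. For $u,u'$ in such a cell and $v\in\mathcal V$,
$$\mathbb P\big(|v^\top(W(u)-W(u'))|>\kappa\eta2^{11j/24}\big)\le2\exp(-c\kappa^2N\eta\,2^{j/12}).$$
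Since $W$ is piecewise linear, at most $C(2^jN\eta)^2$ pairs need to be checked at level $j$. We may therefore assume that all these increment bounds hold.

Let $W_\circ$ interpolate $W$ linearly between the endpoints of the cells, and put $G=J-\tilde J^\eta$. In
$$v^\top\langle W-W_\circ,G\rangle=\int v^\top(W-W_\circ)\,d(\mu_J-\mu_{\tilde J^\eta}),$$
the left block of level $j$ contributes at most
$$C\kappa\eta2^{11j/24}\cdot J_0(2^j\eta)/(2^j\eta).$$
The term $v^\top\langle W_\circ,G\rangle$ is a sum over cells of a slope times an increment of $G$. By the definition of $\mathcal N_\eta$, the left cells of level $j$ contribute at most
$$C2^{j/6}\cdot\kappa2^{11j/24-5j/6}\cdot2^{-j/3}J_0(2^j\eta).$$
Both bounds equal $C\kappa2^{-13j/24}J_0(2^j\eta)$. Adding the right half gives
$$|h^\top\langle W,J-\tilde J^\eta\rangle|\le C\kappa\Gamma_\eta|h|.\tag{13}$$
In particular, $|h^\top\langle W,J\rangle|\le C\kappa\eta\sigma$.

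**Step 2: a lower bound on $B_u$.** Consider $u=k/N$ with $\bar u\ge\eta/2$, and put $w_k=\kappa N\eta^{3/4}\bar u^{1/4}$. Failure probabilities of the form $e^{Cd-cw_k}$ sum over $k$ to at most $e^{-c_\kappa N\eta}$. By (3), we may assume that
$$\tfrac12\le N|U_i-U_k|/|i-k|\le\tfrac32\qquad\text{whenever }|i-k|\ge w_k.\tag{14}$$
Taking $i=0$ and $i=N+1$ shows that $\bar U_k\asymp\bar u$ and $J_0(U_k)\asymp J_0(u)$.

For a unit vector $v$, the moment assumptions give $\mathbb E(v^\top Z_i)_+=\frac12\mathbb E|v^\top Z_i|\ge c$. Hence $\mathbb P(v^\top Z_i\ge c)\ge c$, after decreasing $c$. Every window of $j$ consecutive rows contains at least $j/2$ i.i.d. rows. Apply the VC inequality to half-spaces in each subspace of $\mathcal C$. We may then assume that, for some $c_0>0$, all $j\ge w_k$ and all unit $v\in\mathcal C$, each of the windows $(k-j,k]$ and $(k,k+j]$ that lies in $[1,N]$ contains at least $c_0j$ indices with $v^\top Z_i\ge c_0$.

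Let $|h|\le\omega$ and $j=\lfloor c_1N|h|J_0(u)\rfloor$, with $c_1$ small. By (4) and (6), $j\le4c_1N\bar u$. If $j\ge w_k$, then (4) and (14) give
$$e_{k+j}-e_{k-j}=\int_{U_{k-j}}^{U_{k+j}}\frac{dv}{J_0(v)}\le Cc_1|h|\le c_0|h|.$$
Start from $S=\{1,\dots,k\}$. Exchange $\lceil c_0j\rceil$ indices of the left window having $Z_i^\top h\ge c_0|h|$ for indices of the right window having $Z_i^\top h\le-c_0|h|$. This shows that $NB_u(h)\ge c_0^2j|h|$. If $j<w_k$, use $B_u\ge0$. In both cases,
$$B_u(h)\ge c|h|^2J_0(u)-C\kappa|h|\eta^{3/4}\bar u^{1/4}.$$
By interpolation this holds for all real $u$ with $\bar u\ge\eta$. Integrating it, and using (12) and Step 1, proves the first part of (11) for $\sigma\le1$. Convexity of $\Delta_J$ and $\Delta_J(0)=0$ extend it to $\sigma>1$.

**Step 3: an upper bound on $B_u$.** Subtracting $e_k$ from each exchanged residual gives
$$NB_{k/N}(h)\le\sum_i(|Z_i^\top h|-|e_i-e_k|)_+.$$
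Concavity and (4) give $J_0(v)\le J_0(U_k)(1+|v-U_k|/\bar U_k)$. So, for $|i-k|\ge w_k$, (14) implies
$$|e_i-e_k|\ge\frac{c\bar u}{J_0(u)}\log\Big(1+\frac{c|i-k|}{N\bar u}\Big).$$
Put $t=c_*\omega$. By (6), we can choose $c_*$ so small that $c\bar u/(2KtJ_0(u))\ge2$. Comparing the sum with an integral then yields
$$\sum_ie^{-|e_i-e_k|/(2Kt)}\le C(NtJ_0(u)+w_k).\tag{15}$$
Apply (2) conditionally on $e$, with $y=w_k$, and interpolate. For all $|h|\le t$ and $\bar u\ge\eta$,
$$B_u(h)\le C\{t^2J_0(u)+t\eta^{3/4}\bar u^{1/4}\}.\tag{16}$$
By (12) and Step 1, $\Delta_J(h)\le C\eta$ when $|h|=t$. Convexity gives the second part of (11). ∎

## 5. Proof of Theorem 1

We first record a deterministic fact. There is a universal $A_0$ such that
$$\mathrm{IS}(J,\tilde J)\le6\rho\quad\Longrightarrow\quad|\log(J/\tilde J)(u)|\le A_0(\rho/\bar u)^{1/3}\ \text{ for }\bar u\ge\rho/2.\tag{17}$$
To see this, put $g=\log(J/\tilde J)$ and $a=|g(u)|$. By (4), $|g|\ge a/2$ within distance $\bar u\min(a,1)/8$ of $u$. Since $e^g-1-g\ge c\min(g^2,|g|)$, we get $c\bar u\min(a^3,a)\le6\rho$, which proves (17). Set $A=2A_0+5$.

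Fix $\kappa$ small, depending only on $K$. At a level $\rho$, with $\sigma=|h|/\omega(\rho)$, (11) then gives
$$\Delta_J(h)\ge-\rho/4,\qquad\Delta_J(h)\ge c\rho\sigma\ \text{ if }\sigma\ge1,\qquad\Delta_J(h)\le0\Rightarrow\sigma\le C\kappa.\tag{18}$$
Let $\Omega_\eta$ be the intersection of the events of Proposition 7 over all dyadic $\rho\ge\eta$. If $N\eta\ge Cd$, its probability is at least $1-Ce^{-cN\eta}$.

**Lemma 8.** On $\Omega_\eta$, every $\theta\in\Theta$ with $L(\theta)\ge L(\theta_0)-\eta$ satisfies
$$J_\theta^\eta\in\mathcal N_\eta,\qquad|h|\le C\omega(\eta),\qquad L(\theta)-L(\theta_0)\le5\eta.$$

*Proof.* Write $J=J_\theta$. By (7),
$$\mathrm{IS}(J^\rho,\tilde J)+\Delta_{J^\rho}(h)\le5\rho\qquad(\rho\ge\eta).\tag{19}$$
We prove that $J^\rho\in\mathcal N_\rho$ by descending through the dyadic levels.

At the first level, $J^{1/2}=\alpha\tilde J^{1/2}$ for some $\alpha>0$. Since $\bar u\le\tilde J^{1/2}/\tilde J\le1$, the first term in (19) is at least $\alpha/4-1-\log\alpha$. By (18), the second is at least $-\alpha/8$. Thus $\alpha/8-\log\alpha\le7/2$, which gives $|\log\alpha|\le5\le A$.

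Now suppose that $J^\rho\in\mathcal N_\rho$ with $\rho>\eta$. By (18) and (19), $\mathrm{IS}(J^\rho,\tilde J)\le6\rho$. We have $J=J^\rho$ where $\bar u\ge\rho$, and $1\le J/J^\rho\le4$ where $\rho/2\le\bar u\le\rho$. So (17) gives $J^{\rho/2}\in\mathcal N_{\rho/2}$.

The other two conclusions follow from (18), (19) and (7) at $\rho=\eta$. ∎

Choose a dyadic $\eta\in[C_1\delta,2C_1\delta)$, with $C_1$ large enough that $\mathbb P(\Omega_\eta)\ge1-e^{-x}$. On $\Omega_\eta$, the set $\{\theta\in\Theta:L(\theta)\ge L(\theta_0)\}$ is bounded by Lemma 8. The function $L$ is continuous by (F3), so an MLE exists. Lemma 8 and (6) give both bounds for it.

For $\check\theta$, we show by induction that
$$L(\theta^{(l)})\ge L(\theta_0)-\rho/2\qquad\text{whenever }\rho=2^{-l}\ge16\eta.$$
At step $1$, the profile used is a multiple of $\tilde J^{1/2}$. At a later step, it belongs to $\mathcal N_\rho$ by the induction hypothesis and Lemma 8. In both cases (18) and (6) show that the minimizer satisfies $|h|\le C\kappa\,\omega(\rho/16)$. The left inequality in (7) and the second part of (11), both at level $\rho/16$, give
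$$L(\theta^{(l)})-L(\theta_0)\ge-C\kappa\rho-\rho/4\ge-\rho/2$$
for small $\kappa$. Hence $L(\check\theta)\ge L(\theta_0)-8\eta$, and Lemma 8 at level $8\eta$ finishes the proof. ∎

## 6. The lower bound and the Hellinger modulus

Fix $\eta\le\frac12$, put $\lambda=1/\omega(\eta)$, and define
$$\phi(z)=\sup_y\{\log f_0(y)-\lambda|z-y|\},\qquad g=e^\phi.$$
The function $\phi$ is concave and $\lambda$-Lipschitz, and $g\ge f_0$. By (4) and (6), $g=f_0$ on an interval containing $[Q_0(\eta),Q_0(1-\eta)]$, and $g\le2\lambda\eta$ at any finite endpoint of that interval. Outside the interval, $\phi$ has slope $\pm\lambda$. Therefore
$$\int(g-f_0)\le4\eta,\qquad\int\phi'^2g\le I_\eta+6\eta\lambda^2=7\eta\lambda^2.$$

Let $k(a)=\int f_0(z)\{\phi(z)-\phi(z+a)\}\,dz$. Since $\int g\phi'=0$, we have $|k'(0)|\le4\eta\lambda$. Integration by parts gives
$$k''(a)=\int f_0(z-a)\,d(-\phi')(z)\le e^{\lambda|a|}\int\phi'^2g\le7\eta\lambda^2e^{\lambda|a|}.$$
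Consequently
$$\mathrm{KL}\Big(f_0(\cdot-a)\,\Big\|\,g\big/\textstyle\int g\Big)\le k(a)+4\eta\le C\eta e^{2\lambda|a|}.\tag{20}$$

**Proof of Theorem 2, with $\omega$ in place of $\omega_H$.** By (20), the laws of $(X,Y)$ with $|\theta_0|\le\omega(\eta)/(2K)$ all have divergence at most $C\eta$ from one reference law. Their pairwise squared Hellinger distances are therefore at most $C\eta$.

Apply Le Cam's two-point bound to $0$ and a one-sparse vector of length $\omega(\eta)/(2K)$. Under one of them, the error is at least $\omega(\eta)/(4K)$ with probability at least $\frac14(1-C\eta)^{2n}$. For $\eta=cx/n$, this probability is at least $e^{-x}$. By (6), this settles the case $d\le C_0x$, for any fixed $C_0$.

Otherwise $d$ is large. By the Varshamov–Gilbert construction, the unit ball of $\Theta$ contains a $c$-separated set of size $e^{cd}$. Scale it by $\omega(\eta)/(2K)$. Fano's inequality gives error at least $c\,\omega(\eta)$ with probability at least
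$$1-\frac{Cn\eta+\log2}{cd}.$$
This exceeds $\frac12$ when $\eta$ is a small multiple of $d/n$ and $C_0$ is large. Apply (6) again. ∎

**Proof that $\omega(\eta)\asymp\omega_H(\eta)$ for $\eta\le c$.** Inequality (20) at $a=0$ and $a=\omega(\eta)$ gives $\omega(\eta)\le\omega_H(C\eta)$. With (6), this yields $\omega(\eta)\le C\omega_H(\eta)$.

Conversely, suppose that $H^2(f_0,f_0(\cdot-t))\le\eta$. Consider model (G) with $X$ uniform on $\{-1,1\}$, $n=\lfloor1/(2\eta)\rfloor$ and $\theta_0\in\{0,t\}$. By the two-point bound, under one of these parameters the MLE errs by at least $t/2$ with probability at least $\frac1{16}$. By Section 5, it errs by more than $C\omega(\eta)$ with probability at most $e^{-3}<\frac1{16}$. Hence $t\le2C\omega(\eta)$. ∎

This completes the proofs of Theorems 1 and 2 as stated.

## 7. Efficiency

Now $I=\|J_0\|^2<\infty$, and $J_0$ vanishes at both ends. Thus $J_0(u)=o(\sqrt{\bar u})$, and $J_0/\bar u\in L^2$ by Hardy's inequality. As $\eta\to0$, we have $I_\eta\to I$, and $\Gamma_\eta=o(\sqrt\eta)$ by dominated convergence.

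Put $\delta=d/n$ and fix $M$. Choose a large constant $M_1$ and a dyadic $\eta\in[M_1\delta,2M_1\delta)$, so that $t=c_*\omega(\eta)\ge M\sqrt\delta$. We work on $\Omega_\eta$. Its probability is at least $1-Ce^{-cM_1}$, and we let $M_1\to\infty$ at the end.

**Lemma 9.** Fix $\gamma\in(0,1)$. Uniformly over $|h|\le M\sqrt\delta$, $\rho\in[\gamma\eta,\eta]$ and profiles $J$ with $J^\eta\in\mathcal N_\eta$,
$$\Delta_{J^\rho}(h)=h^\top S_n+\tfrac12I|h|^2+o_P(\delta).$$

*Proof.* Steps 1–3 treat $\rho=\eta$.

**Step 1: the scores converge.** By (F3), every subsequence has a further subsequence along which $\tilde J\to J_0$ pointwise almost surely. Any sequence $J\in\mathcal N_\eta$ then has the same limit. By concavity, the derivatives converge almost everywhere. They are dominated by $CJ_0/\bar u$. Hence
$$\sup_{J\in\mathcal N_\eta}\|J-J_0\|=o_P(1).\tag{21}$$

**Step 2: the linear term.** Along almost surely convergent subsequences, the functions $u\mapsto J_0'(U_{\lceil Nu\rceil})$ converge almost everywhere to $J_0'$. Their $L^2$ norms converge by the law of large numbers, so they converge in $L^2$. Together with (21), this gives
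$$N^{-1}\sum_i\{a_i(\tilde J^\eta)-J_0'(U_i)\}^2=o_P(1).$$
We have $S_n=-N^{-1}\sum J_0'(U_i)Z_i$. Taking second moments conditionally on $e$ shows that $|\langle W,\tilde J^\eta\rangle-S_n|=o_P(\sqrt\delta)$. By (13), the same holds uniformly over $\mathcal N_\eta$.

**Step 3: the quadratic term.** Fix $a>0$. Let $u=k/N$ with $\bar u\ge a/2$, and put $q=e_k$. We have
$$\min_{|S|=k}\sum_{i\in S}r_i=\max_b\Big\{k(q+b)-\sum_i(q+b-r_i)_+\Big\}.$$
As in Knight's identity [10], it follows that
$$B_u(h)=\min_b\int_{\mathbb R}P_N(E_y)\,dy.\tag{22}$$
Here $P_N$ is the empirical law of the pairs $(e_i,Z_i)$, and
$$E_y=\begin{cases}\{q-y<e\le q,\ Z^\top h-b>y\},&y>0,\\ \{q<e\le q-y,\ Z^\top h-b<y\},&y<0.\end{cases}$$

Let $P=\mathbb EP_N$. As $q,h,b,y$ vary, these sets form a class of VC dimension $O(d)$, and $P(E_y)\le\|f_0\|_\infty|y|$. In (S), $P_N$ is the average of two i.i.d. empirical laws, so the VC inequality still applies. Put $\tau=\delta^{3/8}$. Uniformly in $q,h,b$,
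$$\int_{|y|\le\tau}|P_N(E_y)-P(E_y)|\,dy=O_P\big(\tau\sqrt{\tau\delta\log(1/\delta)}\big)=o_P(\delta).$$
For $|b|\le\sqrt\delta$, the range $|y|>\tau$ contributes at most $N^{-1}\sum(|Z_i^\top h|-\tau/2)_+$ to the integral in (22). This is uniformly $o_P(\delta)$ by (2). Its population counterpart is $o(\delta)$ by the tail assumption.

Since $f_0$ is bounded and uniformly continuous,
$$\int P(E_y)\,dy=\mathbb E\int_0^{Z^\top h-b}\{F_0(q)-F_0(q-y)\}\,dy=\tfrac12f_0(q)(|h|^2+b^2)+o(\delta)$$
uniformly. The integral in (22) is convex in $b$, and $f_0(e_k)=J_0(u)+o_P(1)$ is bounded away from zero. So its minimum is attained in $|b|\le\sqrt\delta$ with probability tending to one. After interpolation,
$$B_u(h)=\tfrac12J_0(u)|h|^2+o_P(\delta)\qquad\text{uniformly for }\bar u\ge a.$$

For $J\in\mathcal N_\eta$, the mass $\mu_J\{\bar u\ge a\}$ is bounded. On the remaining set, (16) and the block bound on $\mu_J$ give
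$$\int_{\bar u<a}\{B_u(h)+J_0(u)|h|^2\}\,d\mu_J\le Ct^2\int_{\bar u<a}(J_0/\bar u)^2\,du+Ct\Gamma_\eta.$$
Here $t^2=O(\delta)$ and $t\Gamma_\eta=o(\delta)$. Let $n\to\infty$ and then $a\to0$. Using (21), we obtain
$$\int B_u(h)\,d\mu_J=\tfrac12|h|^2\langle J_0,J\rangle+o_P(\delta)=\tfrac12I|h|^2+o_P(\delta).$$

**Step 4: smaller $\rho$.** The measure $\mu_{J^\rho}-\mu_{J^\eta}$ is supported on $\{\bar u\le\eta\}$. By (4), its total variation is at most
$$C\{J_0(\eta)+J_0(1-\eta)\}/\rho=o(\eta^{-1/2}).$$
It therefore suffices to show that $|D_u(e+Zh)-D_u(e)|=O_P(\eta^{3/2})$ uniformly on this set.

Put $k=\lceil N\eta\rceil$ and $z_i=(|Z_i^\top h|-(e_i-e_k)_+)_+$. Then $r_i\ge\min(e_i,e_k)-z_i$ for all $i$, and $r_i\le e_i+z_i$ for $i\le k$. For $j\le k$, it follows that
$$\Big|\sum_{i\le j}(r_{(i)}-e_i)\Big|\le\sum_iz_i=O_P(tN\eta),$$
by (2), (15) and (6). The term of $D_u$ involving the mean changes by $O_P(\eta t)$. The right end is treated by reflection. ∎

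**Proof of Theorem 3.** Take $\rho=\gamma\eta$ with $\gamma\le\frac18$. The left inequality in (7) and Lemma 9 give, uniformly for $|h|\le M\sqrt\delta$,
$$L(\theta)-L(\theta_0)\ge-h^\top S_n-\tfrac12I|h|^2-4\gamma\eta-o_P(\delta).$$
Since $\mathbb E|S_n|^2=I\delta$, the right side is at least $-\eta$ outside an event whose limiting probability tends to zero as $M_1\to\infty$. Lemma 8 then gives $J_\theta^\eta\in\mathcal N_\eta$, so Lemma 9 also applies to the right inequality in (7). Let $\gamma\to0$ and then $M_1\to\infty$. For every $M$,
$$\sup_{|h|\le M\sqrt\delta}\big|L(\theta)-L(\theta_0)+h^\top S_n+\tfrac12I|h|^2\big|=o_P(\delta).\tag{23}$$

By Theorem 1, both estimators have $|h|=O_P(\sqrt\delta)$. For the MLE, completing the square in (23) gives $|h+S_n/I|=o_P(\sqrt\delta)$ and the stated likelihood expansion.

By Section 5, the iterate at level $16\eta$ minimizes $\Delta_J$ for some $J\in\mathcal N_{16\eta}$. Lemma 9 at that level and convexity show that this iterate also has $|h+S_n/I|=o_P(\sqrt\delta)$, outside an event of arbitrarily small probability. By (23), its likelihood is within $o_P(\delta)$ of the maximum. The likelihood of $\check\theta$ is at least as large, so (23) gives both conclusions for $\check\theta$. The limit laws follow from the central limit theorem. ∎

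**Proof of Corollary 4.** Here $d=1$. Put $h=\theta_0-\theta^\circ$ and $J=J_{\theta^\circ}$. As in the preceding proof, outside an event of arbitrarily small probability we have $|h|\le M/(2\sqrt n)$ and $J^\eta\in\mathcal N_\eta$, where $\eta$ is of order $1/N$.

The profile $J$ is symmetric and piecewise affine. By (F2), its breakpoints lie in $[1/N,1-1/N]$. Hence, by (4),
$$\sup|J'|\le\Lambda:=NJ(1/N)\le CNJ_0(\eta)=o(\sqrt N).$$
Together with (21), this gives $\|J^{1/N}-J_0\|=o_P(1)$. So the coefficients $a_i=a_i(J^{1/N})$ satisfy $N^{-1}\sum a_i^2\to I$ in probability.

Since $F_N(y-)\le\hat F(y)\le F_N(y)$ at knots, we have $a_i=\psi'(r_{(i)})$ unless $r_{(i)}$ is a knot. At an interior knot, the difference is at most the jump of $\psi'$. At an endpoint, it is at most $2\Lambda$. Each value occurs at most twice in the symmetrized sample. Therefore, for any of the allowed conventions,
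$$\sum_i|a_i-\psi'(r_{(i)})|\le C\Lambda.$$

It follows that $n^{-1}\sum\psi'(Y_i-\theta^\circ)^2\to I$ in probability. It also follows that $-n^{-1}\sum\psi'(Y_i-\theta^\circ)$ differs by $o_P(n^{-1/2})$ from a subgradient of $\Delta_{J^{1/N}}$ at $h$. By Lemma 9 and convexity, every such subgradient equals $S_n+Ih+o_P(n^{-1/2})$. Substituting these two expansions proves the claim. ∎
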